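\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Oc}{\mathbb O}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\Top}{\mathrm{Top}}
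\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\diag}{diag}

\title[Exotic structures via tubes]{Exotic structures on complex and quaternionic hyperbolic manifolds in all dimensions above four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Negatively curved manifolds that are homeomorphic but not diffeomorphic to complex or quaternionic hyperbolic manifolds have so far been obtained from connected sums with exotic spheres, and only in special dimensions. We construct them in every complex dimension $\geq 3$ and every quaternionic dimension $\geq 2$. There are arbitrarily many in a single homeomorphism type, and their sectional curvatures lie in any prescribed neighbourhood of $[-4,-1]$. Except in the complex dimensions $2^j-1$, we find them over a finite cover of every closed complex, quaternionic or Cayley hyperbolic manifold. The smooth structure is changed in a tube around a closed geodesic or a totally real submanifold, and the change is detected in ordinary cohomology.
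\end{abstract}

\maketitle

\section{Introduction}

A closed locally symmetric manifold $M$ of negative curvature is rigid in several senses. In dimension $\geq 3$ its fundamental group determines the locally symmetric metric up to scale \cite{Mos73}. In dimension $\geq 5$ every closed manifold in its homotopy type is homeomorphic to it \cite{FJ93b}. When $M$ is complex hyperbolic of complex dimension $\geq 2$, a closed manifold in its homotopy type with sectional curvatures in $[-4,-1]$ is even isometric to $M$ \cite{Her91,YZ91}.

Smooth rigidity fails. Farrell and Jones found negatively curved exotic smoothings of real hyperbolic manifolds \cite{FJ89}, and then of complex hyperbolic manifolds of complex dimension $4$ and $4t+1$, with curvatures in $[-4-\epsilon,-1+\epsilon]$ \cite{FJ94}. Complex dimensions $7$ and $8$ were added in \cite{Kas15}. Aravinda and Farrell treated the Cayley plane \cite{AF03} and the quaternionic dimensions $2,4,5$ \cite{AF04}. Recently Basu and Biswas \cite{BB26} used $EO$-theory to reach the complex dimensions $36t+5$, $36t+10$, $36t+20$, the quaternionic dimensions $18t+5$, $18t+10$, and finitely many more for each prime $p\geq 5$. Their quaternionic statement asserts negative curvature, without a pinching constant. We settle all real dimensions greater than four.

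\begin{thma}(Theorem \ref{main})
Let $X$ be one of $\C H^m$ $(m\geq 3)$, $\Hyp H^m$ $(m\geq 2)$, $\Oc H^2$. For every $\epsilon>0$ and $k\geq 1$ there are a closed manifold $M$ locally isometric to $X$ and smooth manifolds $N_1,\dots,N_k$ such that\\
a) $M,N_1,\dots,N_k$ are homeomorphic and pairwise non-diffeomorphic;\\
b) each $N_j$ has a Riemannian metric with sectional curvatures in $[-4-\epsilon,-1+\epsilon]$.
\end{thma}

In the complex case the pinching is optimal, since $\epsilon=0$ is excluded by \cite{Her91,YZ91}.

The earlier examples are connected sums $M\#\Sigma$, distinguished from $M$ by showing that $\Sigma$ lies outside the concordance inertia group of the dual projective space. Further spheres outside the inertia group of $\C P^m$ have just been found by Hou, Kong and Xu \cite{HKX26}. (Their density one theorem concerns general smoothings of $\C P^m$, which need not be connected sums.) No computation of inertia groups can give Theorem A. The groups $\Theta_n$ of homotopy spheres are finite, which bounds $k$, and $\Theta_6=\Theta_{12}=0$ \cite{KM63}, which rules out $\C H^3$, $\C H^6$ and $\Hyp H^3$ altogether.

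\subsection{Closed geodesics}
Our first construction changes the smooth structure around a closed geodesic, as Farrell and Jones did for real hyperbolic manifolds in \cite{FJ93a} (see also \cite{BT22}). In even dimension $n$ this brings in $\Theta_{n-1}$, whose subgroup $bP_n$ is almost always non-zero. No arithmetic hypothesis is needed.

\begin{thmb}(Theorem \ref{everylattice})
Let $X$ be as in Theorem A. If $X=\C H^m$, assume that $m+1$ is not a power of $2$. Then $M$ may be chosen to be a finite cover of any given closed manifold locally isometric to $X$.
\end{thmb}

\subsection{Totally real submanifolds}
The excluded values of $m$ are all $3$ modulo $4$. For such $m$ we use a totally real, totally geodesic submanifold of codimension $m$, together with $\pi_m(\Top/O)$. For $m=3$ this is a complex analogue of Ontaneda's construction \cite{Ont94}. Here the number of exotic structures grows quickly with the volume.

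\begin{thmc}(Theorem \ref{count})
Let $m\equiv 3\pmod 4$ and $\epsilon>0$. Every commensurability class of closed arithmetic complex hyperbolic $m$-manifolds of simplest type contains a tower of finite covers $M_a$, with $\vol M_a\to\infty$, such that $M_a$ is homeomorphic to at least
\[\exp\big(c\,(\vol M_a)^{1/(m+2)}\big)\]
pairwise non-diffeomorphic manifolds with sectional curvatures in $[-4-\epsilon,-1+\epsilon]$. The constant $c>0$ does not depend on $a$. For $m=3$ no two of these manifolds are PL-homeomorphic.
\end{thmc}

We show that the submanifold is homologically non-trivial by intersecting it with a second one, following Millson and Raghunathan \cite{MR81}. Since we need non-triviality modulo a prescribed prime, we arrange that the intersection is a single point.

\subsection{The metrics}
Both constructions rest on one geometric statement. Let $T$ be a complete manifold locally isometric to $X$, and $S\subset T$ a closed totally geodesic submanifold of codimension $\geq 2$ that carries $\pi_1T$. If $E$ is the unit normal bundle of $S$, then $T\setminus S=E\times(0,\infty)$.

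\begin{thmd}(Theorem \ref{shell})
Let $\epsilon>0$. Every concordance class of smoothings of $E\times[0,1]$ relative to the boundary can be inserted into a shell $E\times[r_0,R]\subset T$ in such a way that the resulting smoothing of $T$ has a metric with curvatures in $[-4-\epsilon,-1+\epsilon]$, equal to the original metric outside the shell.
\end{thmd}

The idea is to deform the metric slowly to one of almost constant curvature, where regluing is possible. It is due to Farrell and Jones \cite{FJ94} when $S$ is a point in $\C H^m$. It was carried out for a point in $\Oc H^2$ in \cite{AF03}, and for a complex hypersurface by Minemyer \cite{Min23}. We work far from $S$, where the geometry is modelled on solvable groups of the kind studied in \cite{EH96}. This treats all $X$ and all $S$ at once.

\subsection{The remaining cases}
We do not settle Theorem A in real dimension four, that is, for $\C H^2$ and $\Hyp H^1$; the smoothing theory that we use is unavailable there. We also do not prove Theorem B for $\C H^m$ with $m=2^j-1$. In those dimensions our examples are the ones from Theorem C.

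\begin{notation}
The following conventions hold throughout.
\begin{itemize}
\item $X$ is one of the spaces in Theorem A, scaled to have curvatures in $[-4,-1]$, and $n\geq 6$ is its real dimension. An \emph{$X$-manifold} is a complete connected manifold locally isometric to $X$.
\item A metric is \emph{$\epsilon$-pinched} if its sectional curvatures lie in $[-4-\epsilon,-1+\epsilon]$.
\item $O$, $PL$, $\Top$, $G$ are the usual stable groups and monoid, and $SG$ is the identity component of $G$.
\item $\iota$ is the generator of $H^d(S^d)$, and $\PD$ denotes Poincar\'e duality.
\item For a compact interval $I$ we identify $(E\times I)/(E\times\partial I)$ with $\Sigma E_+$.
\end{itemize}
\end{notation}

\subsection{Organization}
The curvature estimates are in \S\ref{secmetric}, and the smoothing theory is in \S\ref{secsmooth}. In \S\ref{seccovers} we find covers in which suitable submanifolds have wide tubes. Theorems A, B and C are deduced in \S\ref{secappl}.

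\section{Pinched metrics on tubes}\label{secmetric}

We show that a sufficiently wide tube can be reglued by any diffeomorphism of its boundary, at an arbitrarily small cost in pinching.

\subsection{The solvable models}
Let $\fv,\fz$ be Euclidean spaces and $B:\Lambda^2\fv\to\fz$ a linear map. Let $\fs(B)$ be the orthogonal sum $\R A\oplus\fv\oplus\fz$, with $|A|=1$, made into a Lie algebra by
\[[A,U]=U,\quad [A,Z]=2Z,\quad [U,V]=2B(U,V),\quad [\fv\oplus\fz,\fz]=0\]
for $U,V\in\fv$ and $Z\in\fz$. By its curvature we mean that of the associated left invariant metric.

\begin{lemma}\label{model}
If the sectional curvatures of $\fs(B)$ lie in $[-4,-1]$, then so do those of $\fs(tB)$ for $0\leq t\leq 1$.
\end{lemma}

\begin{proof}
Define skew maps $j_Z$ of $\fv$ by $\la j_ZU,V\ra=\la B(U,V),Z\ra$. Every plane is spanned by vectors
\[\xi=sA+U+Y,\qquad \eta=V+Z\qquad (U,V\in\fv,\ Y,Z\in\fz),\]
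which we do not assume to be orthonormal. Let $K_t$ be the curvature of this plane in $\fs(tB)$, multiplied by $|\xi\wedge\eta|^2$. By \cite[7.30]{Bes87},
\begin{align*}
K_1={}&-\tfrac34|[\xi,\eta]|^2-\tfrac12\la[\xi,[\xi,\eta]],\eta\ra-\tfrac12\la[\eta,[\eta,\xi]],\xi\ra\\
&+|Q(\xi,\eta)|^2-\la Q(\xi,\xi),Q(\eta,\eta)\ra,
\end{align*}
where $2\la Q(\xi,\eta),\zeta\ra=\la[\zeta,\xi],\eta\ra+\la[\zeta,\eta],\xi\ra$. Writing $W=B(U,V)$, we have $[\eta,[\eta,\xi]]=0$ and
\begin{align*}
[\xi,\eta]&=sV+2sZ+2W,\qquad [\xi,[\xi,\eta]]=s^2V+4s^2Z+6sW,\\
Q(\xi,\eta)&=(\la U,V\ra+2\la Y,Z\ra)A-\tfrac s2V-j_ZU-j_YV-sZ,\\
Q(\xi,\xi)&=(|U|^2+2|Y|^2)A-sU-2j_YU-2sY,\\
Q(\eta,\eta)&=(|V|^2+2|Z|^2)A-2j_ZV.
\end{align*}
Put $P=U\otimes Z-V\otimes Y$, so that
\[|\xi\wedge\eta|^2=s^2|V|^2+s^2|Z|^2+|U\wedge V|^2+|P|^2+|Y\wedge Z|^2.\]
Substituting, and then replacing $B$ by $tB$, we get
\begin{equation}\label{curv}
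F_t(s):=-K_t-|\xi\wedge\eta|^2=3|sZ+tW|^2+\alpha+t^2\beta,
\end{equation}
where
\[\alpha=|P|^2+3|Y\wedge Z|^2\geq 0,\qquad \beta=4\la j_YU,j_ZV\ra-|j_ZU+j_YV|^2\]
depend on neither $s$ nor $t$. By hypothesis $F_1(s)\geq0$ for all $s$. Hence $F_0(s)\geq 0$, and for $0<t\leq 1$
\[F_t(s)=t^2F_1(s/t)+(1-t^2)\alpha\geq 0.\]
This is the upper curvature bound.

For the lower bound put $H_t=K_t+4|\xi\wedge\eta|^2$ and $\mu=s\la Z,W\ra$. From \eqref{curv},
\begin{gather*}
H_0=3s^2|V|^2+3|U\wedge V|^2+2|P|^2,\\
H_t=t^2H_1+(1-t)\big((1+t)H_0-6t\mu\big).
\end{gather*}
The hypothesis for the plane spanned by $U$ and $V$ gives $|W|\leq|U\wedge V|=|U^\perp||V|$, where $U^\perp$ is the component of $U$ orthogonal to $V$. Projecting $P$ to $V^\perp\otimes\fz$ gives $|U^\perp||Z|\leq|P|$. Therefore $3|\mu|\leq 3|s||V||P|\leq H_0$. Since $2t\leq 1+t$ and $H_1\geq0$, we conclude that $H_t\geq 0$.
\end{proof}

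\subsection{The metric far from the core}\label{tubes}
Let $X_0\subset X$ be a complete totally geodesic submanifold of codimension $\geq 2$. Let $\Gamma_0$ be a torsion-free discrete group of isometries of $X$ that preserves $X_0$, with $S=\Gamma_0\backslash X_0$ compact. We call $T=\Gamma_0\backslash X$ the \emph{tube with core $S$}, and write $T(R)$ for the closed $R$-neighbourhood of $S$ in $T$. If $\Gamma_0\subset\Gamma$ and $T(R)\to\Gamma\backslash X$ is injective, we say that $S$ \emph{has a tube of radius $R$} in $\Gamma\backslash X$. This holds as soon as $d(gX_0,X_0)>2R$ for all $g\in\Gamma\setminus\Gamma_0$.

Let $E$ be the unit normal bundle of $S$. The normal exponential map identifies $T\setminus S$ with $E\times(0,\infty)$, and the metric with $dr^2+g_r$.

\begin{lemma}\label{asymp}
There are a splitting $TE=\HH\oplus\VV$ and metrics $g_\HH$, $g_\VV$ on the summands such that
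\[g_r=e^{2r}g_\HH+e^{4r}g_\VV+k_r,\]
where $k_r$ and each of its derivatives are bounded on $E\times[1,\infty)$.
\end{lemma}

\begin{proof}
For $w\in E$, the normal connection identifies $T_wE$ with the space of pairs $(a,b)$, where $a$ is tangent to $S$ and $b$ is orthogonal to $S$ and to $w$. The negative of the Jacobi operator on $w^\perp$ has eigenvalues $1$ and $4$, with constant multiplicities. Let $\Lambda$ be its positive square root. As $S$ is totally geodesic, the Jacobi field determined by $(a,b)$ has initial value $a$ and initial derivative $b$. As the curvature tensor is parallel, this field is given in a parallel frame by
\[e^{r\Lambda}\psi_++e^{-r\Lambda}\psi_-,\qquad \psi_\pm=\tfrac12(a\pm\Lambda^{-1}b).\]
If $\psi_+=0$, then $\la\Lambda^{-1}b,b\ra=-\la a,b\ra=0$, so $b=a=0$. Thus $\psi_+:T_wE\to w^\perp$ is an isomorphism. Use it to pull back the two eigenspaces of $\Lambda$, with their metrics. This defines $\HH,\VV,g_\HH,g_\VV$, and the remainder is $k_r=2\la\psi_+,\psi_-\ra+|e^{-r\Lambda}\psi_-|^2$.
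\end{proof}

For functions $u(r)$ and $v(r)$, write $g_{u,v}=dr^2+e^{2u}g_\HH+e^{2v}g_\VV$.

\begin{lemma}\label{estimate}
There is a constant $C$, depending only on $T$, with the following properties.\\
a) If $\chi(r)$ satisfies $|\chi|,|\chi'|,|\chi''|\leq1$, then for $r\geq C$ the tensor $g_{r,2r}+\chi k_r$ is a metric with sectional curvatures within $Ce^{-r}$ of $[-4,-1]$.\\
b) Let $0<\delta<1$. Suppose that
\[u\leq v\leq 2u,\qquad 1\leq u',v'\leq 2+\delta,\qquad e^{-u},\,|u''|,\,|v''|\leq\delta,\]
and that for each $r$ either
\[\text{(i) } u'=1\text{ and }|v'-2|\leq\delta,\qquad\text{or}\qquad\text{(ii) } e^{v-2u}\leq\delta.\]
Then the sectional curvatures of $g_{u,v}$ are within $C\delta$ of $[-4,-1]$.
\end{lemma}

\begin{proof}
Cover $E$ by finitely many compact sets, each lying in the domain of a frame $Y_1,\dots,Y_{n-1}$ that is adapted to the splitting and orthonormal for $g_\HH+g_\VV$. Write $[Y_i,Y_j]=\sum_l C_{ij}^lY_l$. Put $w_i=u$ if $Y_i\in\HH$ and $w_i=v$ if $Y_i\in\VV$. The frame $e_0=-\partial_r$, $e_i=e^{-w_i}Y_i$ is orthonormal for $g_{u,v}$, and
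\[[e_0,e_i]=w_i'e_i,\qquad [e_i,e_j]=\sum_l e^{w_l-w_i-w_j}C_{ij}^le_l.\]
Assume that $u\leq v\leq 2u$ and $1\leq u',v'\leq3$. The exponential factor equals $t:=e^{v-2u}\leq1$ when $Y_i,Y_j\in\HH$ and $Y_l\in\VV$. In all other cases it is at most $e^{-u}$.

By the Koszul formula, each component of the curvature tensor is a universal quadratic expression in the structure functions, plus a universal linear expression in their derivatives along the frame. So at $(x,r)$, up to an error
\begin{equation}\label{error}
O\big(e^{-u}+|u''|+|v''|+|t'|\big),
\end{equation}
the curvature tensor is the value of the quadratic expression on the brackets
\begin{equation}\label{frozen}
[e_0,U]=u'U,\quad [e_0,Z]=v'Z,\quad [U,V]=2tB_x(U,V)
\end{equation}
for $U,V\in\HH_x$ and $Z\in\VV_x$. Here $2B_x$ is the $\VV$-component of the bracket of sections of $\HH$. All the implied constants depend only on $T$.

First take $(u,v)=(r,2r)$, so that $t=1$ and \eqref{frozen} is $\fs(B_x)$. Adding $\chi k_r$ changes the Gram matrix of the frame, and its first two derivatives along the frame, by $O(e^{-2r})$. So the curvature tensor of $g_{r,2r}+\chi k_r$ is within $O(e^{-r})$ of that of $\fs(B_x)$. For $\chi=1$ this is the metric of $T$. Letting $r\to\infty$, we see that $\fs(B_x)$ has curvatures in $[-4,-1]$. This proves a).

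For b), note that $t'=(v'-2u')t$, so the error \eqref{error} is $O(\delta)$ in both cases. In case (i) the brackets \eqref{frozen} are within $O(\delta)$ of those of $\fs(tB_x)$, and Lemma \ref{model} applies. In case (ii) they are within $O(\delta)$ of the brackets with $t=0$. For those the curvature operator is diagonal, with eigenvalues among $-u'^2$, $-u'v'$, $-v'^2$. These lie in $[-(2+\delta)^2,-1]$.
\end{proof}

\subsection{Regluing}

\begin{prop}\label{reglue}
Let $\phi$ be a diffeomorphism of $E$ and let $\epsilon>0$. There are numbers $0<r_0<r_1$ and $b>0$, and an $\epsilon$-pinched metric on $E\times[r_0,r_1]$, that equals $dr^2+g_r$ near $r_0$ and $dr^2+\phi^*g_{r+b}$ near $r_1$.
\end{prop}

\begin{proof}
Fix $0<\delta<1$ with $C\delta<\epsilon$, and put $r_*=8+(11-\delta)/\delta$. Let $(u_0,v_0)$ be the continuous piecewise linear function that equals $(r,2r)$ for $r\leq2$ and then has the following slopes.
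\[
\begin{array}{c|ccccc}
r&[2,3]&[3,6-\delta]&[6-\delta,8]&[8,r_*]&[r_*,\infty)\\ \hline
u_0'&1&2&1&1&1\\
v_0'&2-\delta&1&1&2+\delta&2
\end{array}
\]
Smooth it by convolution with an even, non-negative bump function of integral $1$ supported in $[-\frac14,\frac14]$. For $r\geq 1$ the result satisfies $u_0\leq v_0\leq 2u_0$, and moreover
\begin{itemize}
\item $(u_0,v_0)=(r,2r)$ on $[1,\frac32]$;
\item $2u_0-v_0\geq\delta/4$ on $[\frac52,\frac{17}2]$, while $u_0'=1$ and $|v_0'-2|\leq\delta$ elsewhere;
\item $u_0=v_0=r+3-\delta$ on $[\frac{13}2,\frac{15}2]$;
\item $u_0=r+3-\delta$ and $v_0=2u_0$ for $r\geq r_*+\frac12$.
\end{itemize}
For large $\rho$ put
\[(u,v)(r)=\rho\cdot(u_0,v_0)(r/\rho),\quad r_0=\rho,\quad r_1=(r_*+1)\rho,\quad b=(3-\delta)\rho.\]
On $[r_0,r_1]$ we have $u\geq\rho$ and $u'',v''=O(1/\rho)$. Where condition (i) of Lemma \ref{estimate} fails, $e^{v-2u}\leq e^{-\rho\delta/4}$. So $g_{u,v}$ is $\epsilon$-pinched once $\rho$ is large.

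On the first and last intervals of length $\rho/2$, use a cutoff to add $k_r$ and $k_{r+b}$ respectively. The metric now equals $dr^2+g_r$ near $r_0$ and $dr^2+g_{r+b}$ near $r_1$. By Lemma \ref{estimate} a), it is still $\epsilon$-pinched for large $\rho$.

It remains to insert $\phi$, which we do as in \cite{FJ89}. For $r\geq 15\rho/2$, pull the metric back by $\phi\times\mathrm{id}$. On $[13\rho/2,15\rho/2]$ the metric is $dr^2+e^{2(r+b)}h$, where $h=g_\HH+g_\VV$. Replace it there by
\[dr^2+e^{2(r+b)}h_{\lambda(r/\rho)},\qquad h_\lambda=(1-\lambda)h+\lambda\phi^*h,\]
where $\lambda$ is a fixed smooth function to $[0,1]$ that is $0$ near $\frac{13}2$ and $1$ near $\frac{15}2$. Choose local $h_\lambda$-orthonormal frames depending smoothly on $\lambda$, and rescale them as in Lemma \ref{estimate}. Then $[e_0,e_i]=e_i+O(1/\rho)$ and $[e_i,e_j]=O(e^{-\rho})$, and the derivatives of the structure functions tend to $0$ as $\rho\to\infty$. So the curvatures on this interval tend uniformly to $-1$.
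\end{proof}

\section{Smoothings supported near a submanifold}\label{secsmooth}

We translate Proposition \ref{reglue} into smoothing theory, and then find smoothings that ordinary cohomology can see.

\subsection{Concordance classes}
Let $M$ be a compact smooth manifold of dimension $\geq 6$. By \cite[Essay IV]{KS77}, concordance classes of smoothings that agree with the given one near $\partial M$ correspond bijectively to $[M/\partial M,\Top/O]$. The correspondence is natural for diffeomorphisms and covering maps. Extending a smoothing of a codimension zero submanifold by the given structure corresponds to composing with the collapse map. We write $M_c$ for a smoothing in the class $c$.

The next proposition is the standard argument from \cite{FJ89}.

\begin{prop}\label{orbits}
Let $M$ be a closed $X$-manifold. If $M_c$ and $M_{c'}$ are diffeomorphic, then $c=g^*c'$ for an isometry $g$ of $M$.
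\end{prop}

\begin{proof}
A diffeomorphism $f:M_c\to M_{c'}$ is a homeomorphism of $M$, and is homotopic to an isometry $g$ by \cite{Mos73}. The homotopy gives a homotopy equivalence of $M\times[0,1]$ that restricts to $f$ and $g$ on the ends. By the topological rigidity theorem \cite{FJ93b}, it is homotopic relative to the boundary to a homeomorphism. Pulling back $M_{c'}\times[0,1]$ by this homeomorphism gives a concordance from $c$ to $g^*c'$.
\end{proof}

\begin{thm}\label{shell}
Let $T$ and $E$ be as in \S\ref{tubes}, let $c\in[\Sigma E_+,\Top/O]$, and let $\epsilon>0$. There are $0<r_0<R$ and an $\epsilon$-pinched metric on $(E\times[r_0,R])_c$ that agrees with the metric of $T$ near the boundary.
\end{thm}

\begin{proof}
The cobordism $(E\times[0,1])_c$ is topologically a product, so its Whitehead torsion vanishes \cite{Cha74}. Its dimension is $n\geq6$. By the $s$-cobordism theorem and the uniqueness of collars, there is a diffeomorphism
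\[E\times[0,1]\to(E\times[0,1])_c\]
that is the identity near $E\times0$ and has the form $\phi\times\mathrm{id}$ near $E\times1$. Apply Proposition \ref{reglue} to $\phi$, and put $R=r_1+b$. After reparametrizing the intervals we have a diffeomorphism $E\times[r_0,r_1]\to(E\times[r_0,R])_c$ that is the identity near the inner end and $(x,r)\mapsto(\phi(x),r+b)$ near the outer end. Push the metric forward along it.
\end{proof}

Suppose that $S$ has a tube of this radius $R$ in a closed $X$-manifold $M$. Let $\pi:M\to\Sigma E_+$ collapse the complement of the shell. Then $M_{c\circ\pi}$ has an $\epsilon$-pinched metric. The radius $R$ depends only on $T$, $c$ and $\epsilon$, so it can be fixed before $M$ is chosen.

Suppose also that $M$ and $S$ are oriented, that $S$ has codimension $d$, and that $y\in H^{d-1}(E;\Z)$ restricts to the generator on each fibre. The coboundary of $y$ is then the Thom class of the normal bundle, so
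\begin{equation}\label{thom}
\pi^*(\Sigma y)=\pm\PD[S]\in H^d(M;\Z).
\end{equation}

\subsection{Detection in cohomology}
We use the following facts.

\begin{enumerate}
\item $\Top/O=\Omega^\infty\mathbf t$ for a connective spectrum $\mathbf t$ \cite{BV73}. It is $2$-connected, $\pi_3=\Z/2$, and $\pi_d=\Theta_d$ for $d\geq5$ \cite{KS77}.
\item For $l\geq2$, the order of the finite group $\Theta_{4l-1}$ is divisible by $2^{2l-1}-1$, since this holds for its subgroup $bP_{4l}$ \cite{KM63}.
\item Let $i\equiv2\pmod4$, with $i+2$ not a power of $2$. By Brumfiel, Madsen and Milgram \cite{BMM73}, there is a class $K_i\in H^i(G/\Top;\F_2)$ that is non-zero on $\pi_i(G/\Top)=\Z/2$ and pulls back to zero in $SG$.
\end{enumerate}
The class in (3) also pulls back to zero in $G/O$. Indeed, $H^*(SG;\F_2)\to H^*(SO;\F_2)$ is onto, because Stiefel--Whitney classes are defined for spherical fibrations. So $H^*(G/O;\F_2)\to H^*(SG;\F_2)$ is injective by the Leray--Hirsch theorem.

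\begin{prop}\label{detect}
Let $d\geq3$ be odd, with $d+3$ not a power of $2$. There are a prime $p=p(d)$ and $\sigma\in\pi_d(\Top/O)$ with the following properties.\\
a) If $Y$ is a finite complex and $f,f':Y\to S^d$ satisfy $\sigma f\simeq\sigma f'$, then $f^*\iota=f'^*\iota$ in $H^d(Y;\F_p)$.\\
b) If $d\equiv3\pmod4$, there is $\kappa\in H^d(\mathbf t;\F_p)$ with $\sigma^*\kappa=\iota$. In this case $p\geq d$ when $d\geq7$.
\end{prop}

We also write $\kappa$ for the induced class in $H^d(\Top/O;\F_p)$.

\begin{proof}
For $d\equiv3\pmod4$ it suffices to prove b). For $d=3$, take $p=2$ and the fundamental class. Let $d=4l-1\geq7$. By Zsigmondy's theorem \cite{Zsi92} there is a prime $p$ modulo which $2$ has order exactly $2l-1$. Then $2(2l-1)$ divides $p-1$, so $p\geq d$. By (2) there is a surjection $\pi_d(\mathbf t)\to\F_p$; let $\sigma$ map to $1$. The stable stems $\pi_i^s$ have no $p$-torsion for $0<i<2p-3$, so the Hurewicz map $\pi_d(\mathbf t)\to H_d(\mathbf t;\Z)$ is an isomorphism at $p$. The universal coefficient theorem now gives $\kappa$.

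For $d\equiv1\pmod4$, take $p=2$. Let $\theta$ generate $\pi_{d+1}(G/\Top)$, and let $\sigma$ be its boundary in the fibration $\Top/O\to G/O\to G/\Top$. This is the Kervaire sphere. If $\sigma f\simeq\sigma f'$, then by exactness
\[\theta\circ\Sigma f-\theta\circ\Sigma f'\in[\Sigma Y_+,G/\Top]\]
lifts to $G/O$. So it pulls $K_{d+1}$ back to zero. The pullback of a cohomology class is additive on maps out of a suspension, and therefore $\Sigma(f^*\iota-f'^*\iota)=0$.
\end{proof}

\begin{lemma}\label{realclass}
Let $X=\C H^m$ with $m\equiv3\pmod4$, and let the core $S$ be oriented and totally real of dimension $m$. Let $p$ and $\kappa$ be as above, for $d=m$. There are $y\in H^{m-1}(E;\Z)$, restricting to the generator on each fibre, and $c\in[\Sigma E_+,\Top/O]$, such that $c^*\kappa$ is a unit multiple of $\Sigma y$ modulo $p$.
\end{lemma}

\begin{proof}
The complex structure identifies the normal bundle with $TS$. For $m=3$ this bundle is trivial, and we take for $c$ the composite of $\sigma$ with the suspension of the projection $E_+\to S^2$.

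Let $m\geq7$. The Euler class vanishes because $m$ is odd, so $y$ exists. In the Atiyah--Hirzebruch spectral sequence for stable cohomotopy, the differentials on $\Sigma y$ lie in subquotients of $H^{m+i+1}(\Sigma E_+;\pi_i^s)$, with $1\leq i\leq m-1$. Since $m-1<2p-3$, these groups have order prime to $p$. So some multiple of $\Sigma y$ by an integer prime to $p$ is induced by a stable map $\Sigma E_+\to S^m$. Its composite with $\sigma:S^m\to\mathbf t$ is adjoint to the required $c$.
\end{proof}

\section{Finite covers with wide tubes}\label{seccovers}

We need covers in which a submanifold has a wide tube and is also non-trivial in homology modulo $p$. To obtain many smooth structures, we must in addition prevent the isometry group from identifying the homology classes.

\subsection{Closed geodesics}
Call a torsion-free cocompact lattice $\Gamma\subset\Isom(X)^\circ$ \emph{admissible} if it embeds in $\bH(\Q)$ as a Zariski dense subgroup consisting of semisimple elements, for some connected, simply connected, semisimple $\Q$-group $\bH\subset GL_N$. This property passes to subgroups of finite index. The strong approximation theorem for finitely generated Zariski dense subgroups \cite{Wei84,Nor87} says that the reduction $\Gamma\to\bH(\F_q)$ is then defined and onto for all but finitely many primes $q$. The following reduction is standard.

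\begin{lemma}\label{admissible}
Every closed $X$-manifold has a finite cover with admissible fundamental group.
\end{lemma}

\begin{proof}
We may assume that $\Gamma\subset\Isom(X)^\circ$. By local rigidity, $\mathrm{Ad}\,\Gamma$ has entries in a number field for a suitable basis \cite[Chapter VII]{Rag72}. Its elements are semisimple because $\Gamma$ is cocompact. Restriction of scalars gives a faithful representation over $\Q$, which over $\C$ is the sum of the Galois conjugates of $\mathrm{Ad}$.

After passing to finite index, the Zariski closure $\bH_0$ of the image is connected. By Borel density it projects onto a simple group in each summand, so its radical is trivial. Let $\bH\to\bH_0$ be the simply connected cover. The cokernel of $\bH(\Q)\to\bH_0(\Q)$ is abelian of finite exponent, so a subgroup of finite index in $\Gamma$ lies in the image. By Selberg's lemma its preimage in $\bH(\Q)$ has a torsion-free subgroup of finite index. That subgroup is Zariski dense, consists of semisimple elements, and injects into $\Gamma$.
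\end{proof}

The \emph{length} of an element of $\Gamma$ is its translation length. A non-trivial element is \emph{primitive} if it is not a proper power.

\begin{lemma}\label{onestep}
Let $\Gamma$ be admissible, $p$ a prime, and $L,R\geq0$. There are a subgroup $\Gamma'$ of finite index and a surjection $\chi:\Gamma'\to\F_p$ such that\\
a) $\chi$ vanishes on all elements of $\Gamma'$ of length $\leq L$;\\
b) every primitive closed geodesic of length $\leq L$ in $\Gamma\backslash X$ has a lift of the same length to $\Gamma'\backslash X$ that has a tube of radius $R$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a finite set of representatives for the non-trivial conjugacy classes of length $\leq L$. For a primitive $f\in\Phi$ with axis $A_f$, the set
\[\{g\in\Gamma\setminus\la f\ra: d(gA_f,A_f)\leq2R\}\]
is a finite union of double cosets of $\la f\ra$. Let $\Psi_f$ be a set of representatives. The centralizer of $f$ in $\Gamma$ is $\la f\ra$, so no element of $\Psi_f$ commutes with $f$.

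Fix a maximal torus $\bT$ of $\bH$. Choose a number field over which $\bT$ splits and every $f\in\Phi$ is conjugate into $\bT$. Enlarge it to contain the $p$-th roots of unity, and the $p$-th roots of all eigenvalues of the elements of $\Phi$. Infinitely many primes $q$ split completely in this field. For a sufficiently large one, reduction at a place above $q$ has the following properties.
\begin{itemize}
\item $\Gamma\to\bH(\F_q)$ is onto, and $p$ divides $q-1$.
\item $\bT$ reduces to a split torus of positive rank, whose character group is generated by its weights on $\F_q^N$.
\item The reduction of each $f\in\Phi$ is conjugate in $\bH(\F_q)$ to an element of $\bT(\F_q)$, and its eigenvalues are $p$-th powers in $\F_q^\times$.
\item For primitive $f\in\Phi$ and $g\in\Psi_f$, the reductions of $f$ and $g$ do not commute.
\end{itemize}
Let $\Gamma'$ be the preimage of $\bT(\F_q)\cong(\F_q^\times)^{\dim\bT}$. Let $\chi$ be the first coordinate, taken modulo $p$-th powers. This is a surjection onto $\F_p$. The first coordinate is a product of integer powers of eigenvalues, which proves a).

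Let $f\in\Phi$ be primitive. As the reduction is onto, $f$ lies in some $\Gamma$-conjugate $\Gamma''$ of $\Gamma'$. The reduction of $\Gamma''$ is abelian. So $\Gamma''$ misses $\Psi_f$, and hence misses the corresponding double cosets. This proves b), since $\Gamma''$ and $\Gamma'$ define isomorphic covers.
\end{proof}

For a closed $X$-manifold $M$, let $V_L(M)\subset H_1(M;\F_p)$ be the span of the closed geodesics of length $\leq L$. This subspace is invariant under every isometry of $M$.

\begin{prop}\label{geodesics}
Let $M_0$ be a closed $X$-manifold, $p$ a prime and $k\geq1$. Suppose that a number $R(T)$ is given for every isometry class of orientable tubes $T$ whose core is a circle. Then there is an oriented finite cover $M$ of $M_0$, with closed geodesics $\gamma_1,\dots,\gamma_k$ of lengths $L_1<\dots<L_k$, such that\\
a) $\gamma_j$ has a tube of radius $R(T_j)$ in $M$, where $T_j=\la\gamma_j\ra\backslash X$;\\
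b) $[\gamma_j]\notin V_{L_{j-1}}(M)$, where $L_0=0$.
\end{prop}

\begin{proof}
Start with an admissible $\Gamma^{(0)}$ of finite index in $\pi_1M_0$. Given $\Gamma^{(j-1)}$ and $L_{j-1}$, Lemma \ref{onestep} with $L=L_{j-1}$ and $R=1$ provides $\Gamma^{(j)}$ and $\chi_j$. Every non-trivial element is a power of a primitive one, so there is a primitive $\gamma_j\in\Gamma^{(j)}$ with $\chi_j(\gamma_j)\neq0$. Its length $L_j$ exceeds $L_{j-1}$.

After $k$ steps, apply the lemma once more, with $L=L_k$ and $R=\max_jR(T_j)$, and call the resulting manifold $M$. Each $\gamma_j$ lifts with the same length through all the later covers, and the last lift satisfies a). The pullback of $\chi_j$ to $M$ is non-zero on this lift and vanishes on $V_{L_{j-1}}(M)$. This gives b).
\end{proof}

\subsection{Totally real submanifolds}\label{real}
Let $F\neq\Q$ be a totally real number field, embedded in $\R$, and let $K$ be a totally imaginary quadratic extension of $F$. Consider a Hermitian form on $K^{m+1}$,
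\[h(z,w)=\sum_{i=0}^m a_iz_i\bar w_i,\qquad a_i\in F,\quad a_0<0<a_1,\dots,a_m,\]
that is definite at the other real places of $F$. An example is $F=\Q(\sqrt2)$, $K=F(\sqrt{-1})$, $a_0=-\sqrt2$, $a_1=\dots=a_m=1$. The group $SU(h,\OO_K)$ is a cocompact lattice in $SU(m,1)$. The closed manifolds commensurable with such quotients of $X=\C H^m$ are called arithmetic \emph{of simplest type}. For the basic facts on arithmetic groups used below we refer to \cite{PR94}.

Assume that $m$ is odd, and fix a prime $p$. Choose distinct $d_0,\dots,d_m\in K$ with $d_i\bar d_i=1$, and put $D=\diag(d_0,\dots,d_m)$. Choose an odd prime $q\neq p$ that splits completely in $K$, and above which all the $a_i$ and $d_i$ are units. Fix one prime $\fq$ of $F$ above $q$, and let
\[\Gamma=\{g\in SU(h,\OO_K): g\equiv1\bmod\fq\OO_K\}.\]
A place of $K$ above $\fq$ embeds $\Gamma$ in the first congruence subgroup of $SL_{m+1}(\Z_q)$. That subgroup is a torsion-free pro-$q$ group, so $\Gamma$ acts freely on $X$.

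The antilinear involutions $\tau_1z=\bar z$ and $\tau_2z=D\bar z$ act isometrically on $X$. Their fixed sets $X_1$ and $X_2$ are totally real, totally geodesic copies of $\R H^m$. In the ball coordinates $\zeta_i=z_i/z_0$ they are given by $\zeta_i=\bar\zeta_i$ and by $\zeta_i=(d_i/d_0)\bar\zeta_i$. So they meet only at the origin, and they meet there transversally.

Let $\Gamma_i$ be the centralizer of $\tau_i$ in $\Gamma$. It is an arithmetic subgroup of the special orthogonal group of the quadratic form that $h$ induces on the $\tau_i$-fixed vectors. This form is anisotropic over $F$, so $\Gamma_i$ is cocompact on $X_i$. As $m$ is odd, all of $SO(m,1)$ preserves the orientation of $\R H^m$. Thus $S=\Gamma_1\backslash X_1$ and $\Gamma_2\backslash X_2$ are closed oriented manifolds.

The next lemma depends on the level of $\Gamma$ being a single prime.

\begin{lemma}\label{separable}
The sets $\Gamma_1$ and $\Gamma_2\Gamma_1$ are closed in the congruence topology of $\Gamma$.
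\end{lemma}

\begin{proof}
The first set is defined by the equation $g=\bar g$. Let $g\in\Gamma$ lie in the closure of the second. By compactness $g=x_2x_1$, where $x_i=(x_{i,v})_v$ lies in the closure of $\Gamma_i$ in $\prod_vSL_{m+1}(\OO_K\otimes_{\OO_F}\OO_{F_v})$. The product runs over the finite places of $F$. Each $x_{i,v}$ preserves $h$ and commutes with $\tau_i$. So the $K$-linear map $w=\tau_2g\tau_1g^{-1}$ satisfies
\[w=x_{2,v}\,\tau_2\tau_1\,x_{2,v}^{-1}=x_{2,v}Dx_{2,v}^{-1}\qquad\text{for all }v.\]
Hence $w$ has the distinct eigenvalues $d_j$. Let $\ell_j\subset K^{m+1}$ be its eigenlines. Then $x_{2,v}$ carries the $j$-th coordinate line to $\ell_j\otimes_FF_v$. In particular $\tau_2$ preserves $\ell_j$.

By Hilbert's Theorem 90, there are non-zero $\tau_2$-fixed vectors $f_j$ on the $j$-th coordinate line and $f_j'\in\ell_j$. Since $x_{2,v}$ commutes with $\tau_2$ and preserves $h$,
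\[x_{2,v}f_j=\lambda_{j,v}f_j',\qquad\lambda_{j,v}\in F_v^\times,\qquad\lambda_{j,v}^2=h(f_j,f_j)/h(f_j',f_j').\]
An element of $F$ that is a square at all finite places is a square in $F$. So $\lambda_{j,\fq}\in F$, and we may rescale $f_j'$ to make $\lambda_{j,\fq}=1$. Then $\lambda_{j,v}=\pm1$ for all $v$.

Define $g_2\in GL_{m+1}(K)$ by $g_2f_j=f_j'$. At each $v$ it differs from $x_{2,v}$ by a diagonal matrix of signs, so it is integral. At $\fq$ it equals $x_{2,\fq}$. So it is special unitary, commutes with $\tau_2$, and is $1$ modulo $\fq$. Therefore $g_2\in\Gamma_2$. Finally $g_2^{-1}g=x_{1,\fq}$ commutes with $\tau_1$, so it lies in $\Gamma_1$.
\end{proof}

\begin{prop}\label{onepoint}
For every $R$ there is a subgroup $\Gamma'\supset\Gamma_1$ of finite index in $\Gamma$ such that $S$ has a tube of radius $R$ in $M'=\Gamma'\backslash X$, and the immersed manifold $S'=(\Gamma'\cap\Gamma_2)\backslash X_2$ meets $S$ exactly once, transversally.
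\end{prop}

\begin{proof}
By cocompactness, the sets
\[\{g\in\Gamma:d(gX_1,X_1)\leq2R\},\qquad\{g\in\Gamma:gX_1\cap X_2\neq\emptyset\}\]
are finite unions of double cosets $\Gamma_1g\Gamma_1$ and $\Gamma_2g\Gamma_1$ respectively. By Lemma \ref{separable}, there is a normal congruence subgroup $\Delta$ such that $\Delta\Gamma_1$ misses the non-trivial double cosets of the first kind, and $\Delta\Gamma_2\Gamma_1$ misses those of the second kind. Put $\Gamma'=\Delta\Gamma_1$. Then $S$ has a tube of radius $R$.

Suppose that $x\in gX_1\cap X_2$ with $g\in\Gamma'$. Then $g=g_2g_1$ with $g_i\in\Gamma_i$, and $g_2=gg_1^{-1}\in\Gamma'\cap\Gamma_2$. The point $g_2^{-1}x$ lies in $X_1\cap X_2$, so it is the origin. Thus exactly one point of $S'$ maps to $S$.
\end{proof}

Let $Q_a$ be the image of $\Gamma'$ in $SL_{m+1}(\Z/q^a)$, and let $M_a\to M'$ be the regular cover with group $Q_a$.

\begin{prop}\label{rank}
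The volume of $M_a$ is bounded above and below by constant multiples of $q^{am(m+2)}$. The components of the preimage of $S$ span a subspace of $H_m(M_a;\F_p)$ of dimension at least $c_0q^{am}$, where $c_0>0$ does not depend on $a$.
\end{prop}

\begin{proof}
By strong approximation the closure of $\Gamma'$ is open in $SL_{m+1}(\Z_q)$, a group of dimension $m(m+2)$. This proves the first statement. Let $P_i\subset Q_a$ be the image of $\Gamma'\cap\Gamma_i$. The group $\Gamma_i$ preserves the symmetric bilinear form $h(z,\tau_iw)$, which is unimodular over $\Z_q$. So $|P_i|=O(q^{am(m+1)/2})$.

Identify the fibre of $M_a$ over the intersection point with $Q_a$. The components of the induced covers of $S$ and $S'$ correspond to the cosets in $Q_a/P_1$ and $Q_a/P_2$. The point $x\in Q_a$ lies on the components $xP_1$ and $xP_2$. With the lifted orientations, all the intersections have the same sign. So, up to an overall sign, the matrix of intersection numbers has entries
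\[|xP_1\cap x'P_2|\in\{0,|P_1\cap P_2|\}.\]
As $Q_a$ is a $q$-group, the non-zero entries are units modulo $p$. Every row has a non-zero entry, and every column has at most $|P_2|$ of them. The supports of a set of columns that spans the column space must cover all $|Q_a|/|P_1|$ rows. Therefore the rank over $\F_p$ is at least
\[\frac{|Q_a|}{|P_1||P_2|}\geq c_0q^{a(m(m+2)-m(m+1))}=c_0q^{am}.\qedhere\]
\end{proof}

\section{Consequences for exotic smooth structures}\label{secappl}

\subsection{Covers of an arbitrary closed manifold}

\begin{thm}\label{everylattice}
Suppose that $n+2$ is not a power of $2$. Let $M_0$ be a closed $X$-manifold, $\epsilon>0$ and $k\geq1$. Then $M_0$ has a finite cover $M$ with smoothings $N_1,\dots,N_k$, each carrying an $\epsilon$-pinched metric, such that $M,N_1,\dots,N_k$ are pairwise non-diffeomorphic.
\end{thm}

\begin{proof}
Take $p$ and $\sigma$ from Proposition \ref{detect}, for $d=n-1$. For each orientable tube $T$ whose core is a circle, choose a trivialization $E\cong S^1\times S^{n-2}$. Let $f_T:\Sigma E_+\to S^{n-1}$ be the suspension of the projection. Let $R(T)$ be the radius that Theorem \ref{shell} provides for $\sigma\circ f_T$ and $\epsilon$.

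Now choose $M$ and $\gamma_1,\dots,\gamma_k$ by Proposition \ref{geodesics}. Let $f_j:M\to S^{n-1}$ be the collapse onto the shell around $\gamma_j$, followed by $f_{T_j}$. Then $N_j=M_{\sigma f_j}$ has an $\epsilon$-pinched metric, and $f_j^*\iota=\pm\PD[\gamma_j]$ by \eqref{thom}. Put also $N_0=M$, with $f_0$ constant and $[\gamma_0]=0$.

Suppose that $N_i$ and $N_j$ are diffeomorphic, with $0\leq i<j$. By Proposition \ref{orbits} there is an isometry $g$ with $\sigma f_j\simeq\sigma f_ig$. By Proposition \ref{detect} a), $f_j^*\iota=g^*f_i^*\iota$ modulo $p$. Hence
\[[\gamma_j]=\pm g_*^{-1}[\gamma_i]\in V_{L_i}(M)\subset V_{L_{j-1}}(M),\]
which contradicts Proposition \ref{geodesics} b).
\end{proof}

The hypothesis always holds when $4$ divides $n$. For $X=\C H^m$ it says that $m+1$ is not a power of $2$. So this proves Theorem B.

\subsection{Complex dimensions congruent to $3$ modulo $4$}

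\begin{thm}\label{count}
Let $m\equiv3\pmod4$ and $\epsilon>0$, and let $h$ be as in \S\ref{real}. There are $c>0$ and a tower of closed manifolds $M_a$, commensurable with $SU(h,\OO_K)\backslash\C H^m$ and with volumes tending to infinity, with the following property. For all large $a$, the manifold $M_a$ has at least $\exp(c(\vol M_a)^{1/(m+2)})$ pairwise non-diffeomorphic smoothings that carry $\epsilon$-pinched metrics. For $m=3$, no two of them are PL-homeomorphic.
\end{thm}

\begin{proof}
Take $p=p(m)$, and define $\Gamma$ and $S$ as in \S\ref{real}. Apply Theorem \ref{shell} to the tube $\Gamma_1\backslash X$ and the class given by Lemma \ref{realclass}. This yields a radius $R$. Let $M'$ and $M_a$ be given by Propositions \ref{onepoint} and \ref{rank} for this $R$.

The preimage in $M_a$ of the shell around $S$ is a disjoint union of shells, one around each component $S_x$ of the preimage of $S$. The new smooth structure and the new metric lift to each of them. For any set $I$ of components, use the lifted structure and metric on the shells indexed by $I$, and the original ones elsewhere. This gives a smoothing $c_I$ of $M_a$ with an $\epsilon$-pinched metric. By \eqref{thom}, the class $c_I^*\kappa$ equals $\sum_{x\in I}\PD[S_x]$ times a unit that does not depend on $I$.

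By Proposition \ref{rank}, we obtain at least $2^{c_0q^{am}}$ concordance classes. By Proposition \ref{orbits}, each diffeomorphism type accounts for at most $|\Isom(M_a)|$ of them. The volumes of orbifold quotients of $X$ have a positive lower bound \cite{KaM68}, so $|\Isom(M_a)|=O(\vol M_a)$. Since $q^{am}$ is comparable to $(\vol M_a)^{1/(m+2)}$, the estimate follows.

Finally, $PL/O$ is $6$-connected, so PL-homeomorphic smooth $6$-manifolds are diffeomorphic.
\end{proof}

Discarding finitely many terms of the tower gives Theorem C.

\subsection{All dimensions}

\begin{thm}\label{main}
Let $X$ be $\C H^m$ with $m\geq3$, $\Hyp H^m$ with $m\geq2$, or $\Oc H^2$. For every $\epsilon>0$ and $k\geq1$, some closed $X$-manifold $M$ has smoothings $N_1,\dots,N_k$, each carrying an $\epsilon$-pinched metric, such that $M,N_1,\dots,N_k$ are pairwise non-diffeomorphic.
\end{thm}

\begin{proof}
Closed $X$-manifolds exist by \cite{Bor63}. If $n+2$ is not a power of $2$, apply Theorem \ref{everylattice}. Otherwise $X=\C H^m$ with $m=2^j-1$ and $j\geq2$, so $m\equiv3\pmod4$. Theorem \ref{count} then gives a manifold $M$ with $k+1$ pairwise non-diffeomorphic $\epsilon$-pinched smoothings. At most one of them is diffeomorphic to $M$.
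\end{proof}

\end{document}
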